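\documentclass[reqno,a4paper,12pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tW}{\widetilde{W}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{constr}[theorem]{Construction}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Multivalued maps of polynomial growth}
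\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Algebraic correspondences for which the number of images of a point grows polynomially under iteration are described in arbitrary dimension. It is shown that, up to a finite extension, each of them is obtained by the coset construction from a semigroup of rational maps that embeds in a virtually nilpotent group. In particular, the number of images grows like an integer power of the number of iterations. The main step is a one-sided version of the theorems of Gromov and Trofimov. It concerns open subsemigroups of totally disconnected locally compact groups, and the ambient group is allowed to be non-unimodular and of exponential growth.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The $k$th iterate of an $n$-valued map usually sends a point to $n^k$ points. For some maps the images merge to such an extent that only polynomially many of them are distinct. A.\,P.~Veselov \cite{Ves91,Ves92} related this phenomenon to integrability and proposed polynomial growth as a test for it. V.\,M.~Buchstaber and Veselov \cite{BV96} then gave a structural notion of integrability: the map should come from an action of a multivalued group (see also \cite{GY07,Kor24,Pos25}). At the end of their classification of involutive commutative two-valued groups, Buchstaber, Gaifullin and Veselov \cite{BGV22} return to the relation between the two notions, and recall in this connection Gromov's theorem on groups of polynomial growth \cite{Gro81}.

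In this paper we prove the analogue of Gromov's theorem for algebraic multivalued maps. It says that polynomial growth is always explained by a coset construction over a virtually nilpotent group. There is no restriction on the dimension or on the number of values, and the map need not be reversible.

Varieties are irreducible and are defined over an algebraically closed field $\Bbbk$ of characteristic zero. For positive characteristic, see Remark~\ref{rem_p}.

\begin{defin}
A \textit{correspondence} on a variety $X$ is a non-empty closed subset $T\subset X\times X$ whose irreducible components are dominant and generically finite over both factors. We regard it as a multivalued map $x\mapsto T(x)$. Its \textit{growth function} $\nu_T(k)$ is the number of distinct points in $T^k(x)$ for general $x$.
\end{defin}

There are two evident ways to produce correspondences of polynomial growth.

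\begin{constr}[Nilpotent coset correspondence]\label{constr_coset}
Let $\Sigma$ be a monoid of dominant rational self-maps of a projective variety $Y$ which is isomorphic to a submonoid of a virtually nilpotent group $\Gamma$. Let $H\subset\Sigma$ be a finite group of automorphisms of $Y$, and let $\pi\colon Y\to Y/H$ be the projection. A finite non-empty set $\CS\subset\Sigma$ with $H\CS H=\CS$ defines a correspondence $T_0$ on $Y/H$ by the formula
$$
T_0(\pi(y))=\{\pi(\sigma(y))\mid \sigma\in\CS\}.
$$
\end{constr}

The set $H\backslash\Sigma/H$ with the multiplication $H\sigma H*H\tau H=[H\sigma h\tau H\mid h\in H]$ is an $|H|$-valued monoid. It is contained in the double coset group $H\backslash\Gamma/H$, see \cite[Section~6]{Buc06}. It acts on $Y/H$, and $T_0$ is the union of the correspondences given by finitely many of its elements.

\begin{constr}[Finite extension]
A correspondence $T$ on $X$ is a \textit{finite extension} of a correspondence $T_0$ on $X_0$ if there is a dominant generically finite rational map $\varphi\colon X\dashrightarrow X_0$ such that $\varphi(T(x))=T_0(\varphi(x))$ for general $x$.
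\end{constr}

Our main result is that these constructions give everything. We write $f\asymp g$ if the ratio $f/g$ lies between two positive constants.

\begin{theorem}\label{theorem_main}
For a correspondence $T$ the following conditions are equivalent:
\begin{itemize}
\item[\textnormal{(1)}] $\nu_T(k)\le k^D$ for some $D$ and infinitely many $k$;
\item[\textnormal{(2)}] $\nu_T(k)\asymp k^d$ for some integer $d\ge0$;
\item[\textnormal{(3)}] $T$ is a finite extension of a nilpotent coset correspondence.
\end{itemize}
If they hold, then the irreducible components of all iterates of $T$ have uniformly bounded degree over the first factor. If, moreover, $T$ is irreducible, then in \textnormal{(3)} one can take $\CS=H\sigma H$, so that $T_0$ is the action of a single element of $H\backslash\Sigma/H$.
\end{theorem}

\begin{example}
Let $Y$ be an abelian variety, $a\in Y$ a point of infinite order, $H=\{\pm1\}$ and $\CS=\{y\mapsto\pm y\pm a\}$. Then $\nu_{T_0}(k)=k+1$. The group $\Gamma$ is infinite dihedral, and $H\backslash\Gamma/H$ is the Buchstaber--Novikov two-valued group, the free single-generated member of the principal series of \cite{BGV22}. For an elliptic curve this is the Euler--Chasles correspondence.
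\end{example}

\begin{example}\label{ex_Heis}
Let $T$ be the union of the graphs of the maps
$$
(x,y,w)\mapsto(x+1,\,y,\,w^2),\qquad (x,y,w)\mapsto(x,\,y+x,\,w^3).
$$
Their compositions are the maps $(x+a,\,y+bx+c,\,w^{2^a3^b})$ with $0\le c\le ab$. Hence $\nu_T(k)=(k^3+5k+6)/6$, and $\Gamma$ is the Heisenberg group. A general point has at least $3^k$ preimages under $T^k$.
\end{example}

\begin{example}
For $T(w)=\pm\sqrt{w^2+1}$ we have $\nu_T(k)=2$. The functions $\sqrt{w^2+k}$ generate an infinite extension of $\Bbbk(w)$, so $T$ cannot be lifted to single-valued maps of a finite cover. It is a finite extension of $x\mapsto x+1$, with $\varphi(w)=w^2$. Thus finite extensions cannot be omitted from Theorem~\ref{theorem_main}.
\end{example}

Let us describe the closest earlier results. If $T$ is symmetric, then the orbit of a generic point is a vertex-transitive graph, and Theorem~\ref{theorem_main} is a translation of the theorem of V.\,I.~Trofimov \cite{Tro84}; see also V.~Losert \cite{Los87}. For single-valued maps that generate a cancellative semigroup, the nilpotency is due to R.\,I.~Grigorchuk \cite{Gri88}. J.~Bell, K.~Huang, W.~Peng and T.~Tucker \cite{BHPT24} analysed the semigroups of rational functions of one variable that have polynomial growth, and proved that all other finitely generated ones grow exponentially. Y.~Zhang \cite{Zha26} obtained such an alternative for regular polynomial endomorphisms of the plane. Finite orbits of correspondences on curves were studied by J.~Bella\"\i che \cite{Bel23}.

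The difficulty in the general case is visible in Example~\ref{ex_Heis}. The orbit graph has polynomial growth forwards and exponential growth backwards, and its automorphism group is not unimodular. The theorems of Gromov, Trofimov and Losert do not apply to such a graph. We prove the following one-sided theorem, from which Theorem~\ref{theorem_main} follows by Galois theory.

\begin{theorem}\label{theorem_group}
Let $G$ be a totally disconnected locally compact group generated by a non-empty compact set $S$, and let $U$ be a compact open subgroup with $USU=S$. Put
$$
P=U\cup S\cup S^2\cup\cdots,\qquad \nu(k)=|S^k/U|.
$$
Suppose that $\nu(k)\le k^D$ for some $D$ and infinitely many $k$. Then $G$ has an open normal subgroup $R$ and a compact open subgroup $V\subset R$ such that
\begin{itemize}
\item[\textnormal{(a)}] the group $G/R$ is finitely generated and virtually nilpotent, and every compact subset of $R$ lies in a compact subgroup of $R$;
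\item[\textnormal{(b)}] $p^{-1}Vp\subset V$ for all $p\in P$;
\item[\textnormal{(c)}] for $p,q\in P$, we have $pR=qR$ if and only if $pV=qV$;
\item[\textnormal{(d)}] $\nu(k)\asymp k^d$ for some integer $d\ge0$.
\end{itemize}
\end{theorem}

By (b), the cosets $pV$ with $p\in P$ form a monoid, although $V$ is usually not normal. By (c), this monoid embeds in $G/R$.

The paper is arranged as follows. Section~\ref{section_Folner} provides almost invariant subsets of $G/U$. In Section~\ref{section_quotient} we enlarge $U$ by all elements that act like elements of $U$ on typical tuples of points of these subsets. This removes the non-unimodularity and leads, through Trofimov's theorem, to the subgroup $R$. Sections~\ref{section_tame} and~\ref{section_V} contain the construction of $V$. In Section~\ref{section_end} we prove Theorem~\ref{theorem_main} and give consequences for semigroups of rational maps and for directed graphs. Section~\ref{section_conclusion} lists what is left open.

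\section{Almost invariant sets}\label{section_Folner}

In Sections~\ref{section_Folner}--\ref{section_V} we work under the hypotheses of Theorem~\ref{theorem_group}. Left multiplication by an element of $S$ embeds $S^k/U$ in $S^{k+1}/U$, so $\nu$ is non-decreasing. Replacing $S$ by $S\cup U$ therefore multiplies $\nu(k)$ by at most $k+1$, and it does not change $P$. Until the proof of assertion (d) we assume that $U\subset S$. Since $\nu(k+l)\le\nu(k)\nu(l)$, the hypothesis gives
\begin{equation}\label{eq_subexp}
\lim_{k\to\infty}\nu(k)^{1/k}=1.
\end{equation}

\begin{lem}\label{lem_Folner}
Let $U'\supset U$ be a subgroup of $G$, and let $F_k$ be the image of $S^k$ in $G/U'$. There are a constant $C\ge1$ and an infinite set $\CK\subset\N$ such that for all $k\in\CK$, all $\ell\ge1$ and all $g\in(S\cup S^{-1})^\ell$,
\begin{equation}\label{eq_Folner}
|F_{k+1}|\le k^C,\qquad |gF_k\setminus F_k|\le\frac{C\ell}{k}\,|F_k|.
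\end{equation}
\end{lem}

\begin{proof}
Put $C=3D+1$, and let $m$ be a large integer with $\nu(m)\le m^D$. If $|F_{k+1}|>(1+C/k)|F_k|$ for all $k$ with $\sqrt m\le k<m$, then $|F_m|\ge m^{C/3}$, which is impossible. So $|F_{k+1}|\le(1+C/k)|F_k|$ for some $k$ in this range. For this $k$ we have $|F_{k+1}|\le m^D\le k^C$.

If $s\in S$, then both $F_k$ and $sF_k$ lie in $F_{k+1}$. Hence $|sF_k\setminus F_k|\le C|F_k|/k$. The function $g\mapsto|gF_k\setminus F_k|$ is subadditive and takes the same value at $g$ and $g^{-1}$, which gives the second inequality.
\end{proof}

\begin{cor}\label{cor_Ore}
For every finite set $B\subset G$ there is $p\in P$ with $Bp\subset P$. In particular, $G=PP^{-1}$.
\end{cor}

\begin{proof}
Take $U'=U$. For large $k\in\CK$, some point $pU\in F_k$ is mapped into $F_k$ by all elements of $B$.
\end{proof}

\section{Construction of a nilpotent quotient}\label{section_quotient}

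In this section we prove assertion (a) of Theorem~\ref{theorem_group}.

\begin{propos}\label{propos_R}
The group $G$ has an open normal subgroup $R$ such that $G/R$ is finitely generated and virtually nilpotent, and every compact subset of $R$ lies in a compact subgroup of $R$.
\end{propos}

We use Trofimov's theorem in the following form, due to R.~Tessera and M.~Tointon \cite[Corollary~2.4]{TT21}.

\begin{theorem}\label{theorem_TT}
Let $\CG$ be a connected locally finite graph, and let $A\subset\Aut\CG$ be a vertex-transitive subgroup. Suppose that the size $\beta(r)$ of a ball of radius $r$ satisfies $\beta(r)\le r^{D'}$ for some $D'$ and infinitely many $r$. Then $A$ has a normal subgroup $A'$ with finite orbits such that $A/A'$ is finitely generated and virtually nilpotent, and acts on the set of $A'$-orbits faithfully and with finite stabilizers.
\end{theorem}

Put $Q=G/U$ and $F_k=S^k/U$. Fix a non-principal ultrafilter on the set $\CK$ of Lemma~\ref{lem_Folner}. For a bounded function $f$ on $Q^j$, let $M_j(f)$ be the limit along this ultrafilter of the averages of $f$ over $F_k^j$. For $E\subset Q^j$ put $\mu_j(E)=M_j(1_E)$. By \eqref{eq_Folner}, the finitely additive probability measure $\mu_j$ is invariant under the diagonal action of $G$. Clearly $\mu_{j+l}(E\times E')=\mu_j(E)\mu_l(E')$.

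For a compact open subgroup $V$ of $G$ and $h\in G$, put
$$
a_j(h,V)=\mu_j\{z\in Q^j\mid hz\in Vz\},\qquad
\tV=\{h\in G\mid a_j(h,V)=1\text{ for all }j\ge1\}.
$$

\begin{lem}\label{lem_tilde}
\textnormal{(a)} If $h\notin\tV$, then $a_j(h,V)\to0$ as $j\to\infty$.

\textnormal{(b)} The set $\tV$ is a subgroup containing $V$, and $\widetilde{gVg^{-1}}=g\tV g^{-1}$ for $g\in G$.

\textnormal{(c)} If $V\subset W$ are compact open subgroups, then $\tW=W\tV$. In particular, $\tV$ has finite index in $\tW$.
\end{lem}

\begin{proof}
If $hz\in Vz$ for a tuple $z$, then the same is true for every part of this tuple. Hence $a_{j+l}\le a_ja_l$, which implies (a).

Let $h,h'\in\tV$. Since $\mu_j$ is invariant, for almost all $z$ we have both $h'z\in Vz$ and $h(h'z)\in Vh'z$, so $hh'z\in Vz$. Also $h(h^{-1}z)\in Vh^{-1}z$, that is, $h^{-1}z\in Vz$, for almost all $z$. Thus $\tV$ is a subgroup. The formula for conjugates follows from invariance as well.

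Let $W=\bigcup_i w_iV$ and $h\in\tW$. Then $\sum_i a_j(w_i^{-1}h,V)\ge1$ for all $j$. By (a), one of the finitely many elements $w_i^{-1}h$ lies in $\tV$. So $\tW\subset W\tV$, and the opposite inclusion is clear.
\end{proof}

\begin{lem}\label{lem_index}
If $V\subset W$ are compact open subgroups, then
$$
\log[\tW:\tV]=\lim_{j\to\infty}M_j\Bigl(\log\frac{|Wz|}{|Vz|}\Bigr).
$$
\end{lem}

\begin{proof}
The function under $M_j$ lies between $0$ and $\log[W:V]$. Both sides of the formula are additive in towers, and $V$ contains an open normal subgroup of $W$. So we may assume that $V$ is normal in $W$.

Then $W$ permutes transitively the $V$-orbits contained in $Wz$. Hence $|Wz|/|Vz|$ is the index in $W$ of the subgroup $W(z)=\{w\in W\mid wz\in Vz\}$. Apply Lemma~\ref{lem_tilde}(a) to representatives of the finitely many cosets of $V$ in $W$. We obtain that $W(z)=W\cap\tV$ on a set whose measure $\mu_j$ tends to $1$. Finally, $[W:W\cap\tV]=[\tW:\tV]$ by Lemma~\ref{lem_tilde}(c).
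\end{proof}

The next lemma shows that $\tU$, unlike $U$, has the same size as its conjugates.

\begin{lem}\label{lem_unimodular}
For every $g\in G$, the subgroup $\tU\cap g\tU g^{-1}$ has the same finite index in $\tU$ and in $g\tU g^{-1}$. Moreover, $\tU g\tU=Ug\tU$.
\end{lem}

\begin{proof}
Put $V=U\cap gUg^{-1}$. By Lemma~\ref{lem_tilde}, the subgroup $\tV$ has finite index in both $\tU$ and $g\tU g^{-1}$, and $\tU g\tU=U\tV g\tU=Ug\tU$. As for any subgroup commensurable with its conjugates, the ratio
$$
\delta(g)=[g\tU g^{-1}:\tV]\,\big/\,[\tU:\tV]
$$
is a homomorphism from $G$ to the positive rational numbers. It suffices to prove that $\delta(s^{-1})=1$ for $s\in S$.

Put $f(z)=\log|Uz|$. Since $|s^{-1}Usz|=|Usz|$, Lemma~\ref{lem_index} gives
$$
\log\delta(s^{-1})=\lim_{j\to\infty}M_j\bigl(f(sz)-f(z)\bigr).
$$
Let $k\in\CK$. The sets $F_k^j$ and $sF_k^j$ lie in the $U$-invariant set $F_{k+1}^j$, on which $0\le f\le jC\log k$ by \eqref{eq_Folner}. They have the same cardinality, and the proportion of points of either set that lie outside the other is at most $jC/k$. So the average of $f(sz)-f(z)$ over $F_k^j$ does not exceed $j^2C^2k^{-1}\log k$ in absolute value. Therefore $M_j(f(sz)-f(z))=0$ for every $j$.
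\end{proof}

\begin{lem}\label{lem_elliptic}
Every compact subset of $\tU$ lies in a compact subgroup.
\end{lem}

\begin{proof}
It is enough to show that $U$ and finitely many elements $h_1,\dots,h_m\in\tU$ generate a compact subgroup. The set $E_i=\{z\in Q\mid h_iz\notin Uz\}$ has measure zero. It is invariant under the subgroup $U\cap h_i^{-1}Uh_i$, which has finite index in $U$. Hence $UE_i$ is a finite union of translates of $E_i$ and has measure zero too.

Choose $z\in Q$ outside all the sets $UE_i$. Then every $h_i$ maps the finite set $Uz$ to itself. So the open subgroup generated by $U$ and the $h_i$ has a finite orbit on $Q$. The stabilizers of points of $Q$ are compact, and therefore this subgroup is compact.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_R}]
Let $\CG$ be the graph on $G/\tU$ in which $g\tU$ is joined to $gs\tU$ for all $g\in G$ and $s\in S$ (loops are discarded). It is connected, and $G$ acts on it transitively. By Lemma~\ref{lem_unimodular}, the ball of radius $r$ about the base vertex is the finite set $(S\cup S^{-1})^r\tU/\tU$.

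Let $\overline G$ be the closure of the image of $G$ in $\Aut\CG$, that is, the Schlichting completion \cite{Sch80}. By Lemma~\ref{lem_unimodular}, all vertex stabilizers in $\overline G$ have the same left Haar measure, which we normalize to be $1$. Then the set $\{g\in\overline G\mid gx=y\}$ has measure $1$ for any vertices $x,y$. Consequently, for every finite set $F$ of vertices,
$$
\int_{\overline G}|gF\cap F|\,dg=|F|^2.
$$

Apply Lemma~\ref{lem_Folner} with $U'=\tU$. Take $F=F_k$ with $k\in\CK$ large, and put $r=\lfloor k/2C\rfloor$. The set $F$ is $\tU$-invariant by Lemma~\ref{lem_unimodular}. An element $g\in\overline G$ that moves the base vertex by at most $r$ agrees on $F$ with an element of $(S\cup S^{-1})^r\tU$. Hence $|gF\cap F|\ge|F|/2$. These elements $g$ form a set of measure $\beta(r)$. It follows that $\beta(r)\le2|F|\le2k^C$.

Thus Theorem~\ref{theorem_TT} applies to the image of $G$ in $\Aut\CG$. Let $R\subset G$ be the preimage of the normal subgroup that it provides. Then $G/R$ is finitely generated and virtually nilpotent, and $R\cap\tU$ has finite index both in $R$ and in $\tU$. The subgroup $R$ is the kernel of the action of $G$ on $G/R\tU$, so it is closed. It has finite index in the open subgroup $R\tU$, so it is open.

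A compact subset of $R$, together with $U\cap R$, generates an open subgroup $J\subset R$. The open subgroup $J\cap\tU$ has finite index in $J$, and hence is compactly generated. By Lemma~\ref{lem_elliptic} it is compact. Therefore $J$ is compact.
\end{proof}

\section{Tame sets}\label{section_tame}

Put $\Gamma=G/R$, and let $\Gamma_+$ be the image of $P$ in $\Gamma$. We say that a subgroup $W$ is \textit{stable} under $h\in G$ if $h^{-1}Wh\subset W$. We shall repeatedly use the following consequence of Proposition~\ref{propos_R}: a relatively compact subset of $R$ with non-empty interior generates a compact open subgroup.

\begin{defin}
A finite set $K\subset\Gamma$ is \textit{tame} if every compact subset of $R$ lies in a compact open subgroup $W\subset R$ that is stable under chosen lifts to $G$ of all elements of $K$. An element $\gamma$ is tame if $\{\gamma\}$ is tame. A subgroup of $\Gamma$ is tame if it is generated as a monoid by a tame set.
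\end{defin}

The choice of lifts does not matter, since $W$ may be required to contain the ratios of two such choices. A conjugate of a tame set is tame. Every finite subset of the monoid generated by a tame set is tame. The empty set is tame.

Our aim is to prove that the image of $S$ is tame. Stable subgroups are a special case of the tidy subgroups of G.~Willis \cite{Wil94}, and the next three statements play the part that the theory of flat nilpotent groups plays in \cite{SW13}. We give direct proofs.

\begin{lem}\label{lem_extend}
Let $K$ be a tame set and $\gamma$ a tame element. If $\gamma K\gamma^{-1}$ lies in the monoid generated by $K$, then $K\cup\{\gamma\}$ is tame.
\end{lem}

\begin{proof}
Let $h$ be a lift of $\gamma$, and let $x_1,\dots,x_m$ be lifts of the elements of $K$. We have $hx_i=y_ihw_i$, where $w_i\in R$ and $y_i$ is a product of elements from $\{x_1,\dots,x_m\}$. Choose a compact open subgroup $W_0\subset R$ that is stable under all $x_i$ and contains all $w_i$ and a given compact subset of $R$. Put $W_{j+1}=\langle W_0,h^{-1}W_jh\rangle$. If $W_j$ is stable under all $x_i$, then
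$$
x_i^{-1}(h^{-1}W_jh)x_i=w_i^{-1}h^{-1}(y_i^{-1}W_jy_i)hw_i\subset W_{j+1},
$$
so $W_{j+1}$ is stable under all $x_i$ too. Since $\gamma$ is tame, all $W_j$ lie in one compact subgroup of $R$. Their union is therefore a compact open subgroup, and it is stable under $h$ and all $x_i$.
\end{proof}

Applying the lemma several times, we obtain the following statement.

\begin{cor}\label{cor_commute}
Let $\Lambda$ be a tame subgroup. Let $\gamma_1,\dots,\gamma_r$ be tame elements that normalize $\Lambda$ and commute pairwise modulo $\Lambda$. Then the union of $\{\gamma_1,\dots,\gamma_r\}$ with any finite subset of $\Lambda$ is tame. In particular, all elements of $\gamma_1\Lambda$ are tame.
\end{cor}

\begin{lem}\label{lem_limit}
Let $\Lambda$ be a tame subgroup, and let $\gamma,\eta$ normalize $\Lambda$ and commute modulo $\Lambda$. If $\gamma\eta^j$ is tame for every $j\ge0$, then $\eta$ is tame.
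\end{lem}

\begin{proof}
Let $g,h$ be lifts of $\gamma,\eta$. For a compact open subgroup $W$ stable under $g$, the index $[W:g^{-1}Wg]$ is a value of the modular function, so it does not depend on $W$. Choose $n$ such that $2^n$ exceeds this index.

Let $A\subset R$ be compact. By Corollary~\ref{cor_commute}, there is a compact open subgroup $W\subset R$ that contains $gAg^{-1}$ and is stable under $g,gh,\dots,gh^n$. Put $W_0=g^{-1}Wg$ and $W_j=\langle h^{-i}W_0h^i\mid0\le i\le j\rangle$. Then
$$
A\subset W_0\subset W_1\subset\dots\subset W_n\subset W.
$$
Since $[W:W_0]<2^n$, we have $W_j=W_{j+1}$ for some $j<n$. This subgroup is stable under $h$.
\end{proof}

The first tame elements come from the growth condition. The counting in the next proof is a version of Milnor's argument \cite{Mil68}.

\begin{lem}\label{lem_Milnor}
Let $\gamma\in\Gamma_+$. Suppose that for every $\eta\in\Gamma$ there is $n\ge1$ with $\eta\gamma^n\in\Gamma_+$. Then $\gamma$ is tame.
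\end{lem}

\begin{proof}
We first show that, for any $h\in S^m$, the compact set $A=h^{-1}S^m\cap R$ lies in a compact open subgroup of $R$ stable under $h$. Note that $A\supset U\cap R$. Put $\psi(x)=h^{-1}xh$ and $W_j=\langle A,\psi(A),\dots,\psi^j(A)\rangle$. These subgroups are compact and open. If $W_j=W_{j-1}$ for some $j$, then this subgroup is stable under $h$, as required.

Otherwise, choose $a_j\in A$ with $\psi^j(a_j)\notin W_{j-1}$ for every $j\ge1$. For $\varepsilon_i\in\{0,1\}$ consider the elements
$$
(ha_k^{\varepsilon_k})\cdots(ha_1^{\varepsilon_1})h
=h^{k+1}\,\psi^k(a_k^{\varepsilon_k})\cdots\psi(a_1^{\varepsilon_1})\in S^{m(k+1)}.
$$
They all lie in $h^{k+1}R$. So two of them that lie in the same left coset of $U$ lie in the same left coset of $U\cap R\subset W_0$. If their exponents differ, we cancel the common left part and find that $\psi^j(a_j)\in W_{j-1}$ for the largest $j$ at which they differ. This is impossible. Hence $\nu(m(k+1))\ge2^k$ for all $k$, which contradicts \eqref{eq_subexp}.

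Now let $g\in P$ be a lift of $\gamma$, and let $u\in R$. By Corollary~\ref{cor_Ore}, $u=pq^{-1}$ with $p,q\in P$. By hypothesis, there are $n\ge1$ and $r\in P$ with $qr\in g^nR$. Then $pr\in g^nR$ as well. Apply the first part of the proof to $h=g^n$, with $m$ so large that $g^n,pr,qr\in S^m$. We obtain a compact open subgroup $W\subset R$ that is stable under $g^n$ and contains $g^{-n}pr$ and $g^{-n}qr$. The compact open subgroup $W'=\langle g^{-i}Wg^i\mid0\le i<n\rangle$ is stable under $g$, and
$$
u=g^n(g^{-n}pr)(g^{-n}qr)^{-1}g^{-n}\in g^nW'g^{-n}.
$$
So $R$ is covered by compact open subgroups stable under $g$. Finitely many of them cover a given compact subset of $R$, and they generate a subgroup of the same kind.
\end{proof}

\section{Construction of a stable compact subgroup}\label{section_V}

Fix a nilpotent normal subgroup $\Gamma_0$ of finite index in $\Gamma$. Consider the series
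$$
\Lambda_0=\Gamma,\qquad\Lambda_1=\Gamma_0,\qquad\Lambda_{i+1}=[\Gamma_0,\Lambda_i]\quad(i\ge1).
$$
Its terms are finitely generated and normal in $\Gamma$, and they are trivial for large $i$. Choose a finite symmetric set $B\subset\Gamma$ that contains $1$ and a generating set of each $\Lambda_i$. Put
$$
\CD=\{\gamma\in\Gamma_0\mid B\gamma\subset\Gamma_+\}.
$$
Clearly $\CD\cdot(\Gamma_+\cap\Gamma_0)\subset\CD$.

\begin{lem}\label{lem_deep}
The set $\CD$ consists of tame elements and generates $\Gamma_0$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor_Ore}, some $\gamma\in\Gamma_+$ satisfies $B\gamma\subset\Gamma_+$. A positive power of it lies in $\CD$. So $\CD$ is non-empty.

Let $\gamma\in\CD$. For any $b_0,\dots,b_{n-1}\in B$, the monoid $\Gamma_+$ contains
$$
(b_0\gamma)\cdots(b_{n-1}\gamma)=b_0\cdot\gamma b_1\gamma^{-1}\cdots\gamma^{n-1}b_{n-1}\gamma^{1-n}\cdot\gamma^n.
$$
We claim that every $\eta\in\Gamma$ has the form $b_0\cdot\gamma b_1\gamma^{-1}\cdots\gamma^{n-1}b_{n-1}\gamma^{1-n}$. Suppose that a product $x$ of this form satisfies $x^{-1}\eta\in\Lambda_i$. Write $x^{-1}\eta$ modulo $\Lambda_{i+1}$ as a product of elements of $B\cap\Lambda_i$, and take these elements as the next $b_j$. Conjugation by $\gamma$ acts trivially on $\Lambda_i/\Lambda_{i+1}$, so the longer product $x'$ satisfies $x'^{-1}\eta\in\Lambda_{i+1}$. The claim follows by induction on $i$.

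Thus $\eta\gamma^n\in\Gamma_+$ for some $n\ge1$, and $\gamma$ is tame by Lemma~\ref{lem_Milnor}. If $\eta\in\Gamma_0$, then $\gamma\cdot\eta\gamma^n\in\CD$. Hence $\CD$ generates $\Gamma_0$.
\end{proof}

\begin{lem}\label{lem_commutator}
The subgroup $\Lambda_2=[\Gamma_0,\Gamma_0]$ is tame, and so is every element of $\Gamma_+\cap\Gamma_0$.
\end{lem}

\begin{proof}
We prove that $\Lambda_i$ is tame for $i\ge2$ by downward induction. Suppose that $\Lambda_{i+1}$ is tame. The group $\Lambda_i/\Lambda_{i+1}$ is central in $\Gamma_0/\Lambda_{i+1}$. Since $\CD$ generates $\Gamma_0$, this group is generated by finitely many commutators $\zeta=\gamma^{-1}\eta^{-1}\gamma\eta$ with $\gamma\in\CD$ and $\eta\in\Lambda_{i-1}$. For such a commutator,
$$
\eta^{-j}\gamma\eta^j\equiv\gamma\zeta^j\pmod{\Lambda_{i+1}},\qquad j\in\Z.
$$
The left-hand side is tame, being conjugate to $\gamma$. By Corollary~\ref{cor_commute}, $\gamma\zeta^j$ is tame for all $j\in\Z$. By Lemma~\ref{lem_limit}, both $\zeta$ and $\zeta^{-1}$ are tame. Corollary~\ref{cor_commute} now shows that $\Lambda_i$ is tame.

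Let $\eta\in\Gamma_+\cap\Gamma_0$ and $\gamma\in\CD$. Then $\gamma\eta^j\in\CD$ for all $j\ge0$. So $\eta$ is tame by Lemma~\ref{lem_limit} with $\Lambda=\Lambda_2$.
\end{proof}

Let $G_0$ and $G_2$ be the preimages in $G$ of $\Gamma_0$ and $\Lambda_2$. Choose a finite set $S_0\subset S$ with $S=S_0(U\cap R)$. Let $\Theta$ be the finite set of words in the alphabet $S_0$ whose prefixes, including the empty prefix and the word itself, lie in pairwise distinct cosets of $G_0$.

Let $t\in\Theta$ and $s\in S_0$. If $ts\notin\Theta$, then $ts=t'e$, where $t'$ is a prefix of $t$ and $e\in P\cap G_0$. In this case
\begin{equation}\label{eq_cycle}
ts=ct',\qquad c=t'et'^{-1}\in G_0.
\end{equation}
Let $c_1,\dots,c_r$ be all the elements $c$ that arise in this way. By induction on the length, every word in $S_0$ is equal in $G$ to a product
\begin{equation}\label{eq_normal_form}
c_{i_1}\cdots c_{i_l}\,t,\qquad t\in\Theta.
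\end{equation}
The images of the $c_i$ in $\Gamma$ are conjugate to elements of $\Gamma_+\cap\Gamma_0$. By Lemma~\ref{lem_commutator} and Corollary~\ref{cor_commute}, they form a tame set together with any finite subset of $\Lambda_2$.

\begin{lem}\label{lem_S_tame}
Every compact subset of $R$ lies in a compact open subgroup $V\subset R$ that is stable under all elements of $P$.
\end{lem}

\begin{proof}
Choose a compact open subgroup $W\subset R$ that is stable under all $c_i$ and contains $U\cap R$ and the given set. Put $V=\langle t^{-1}Wt\mid t\in\Theta\rangle$. This is a compact open subgroup of $R$ containing $W$. Let $t\in\Theta$ and $s\in S_0$. If $ts\in\Theta$, then $(ts)^{-1}W(ts)\subset V$ by definition. Otherwise $(ts)^{-1}W(ts)\subset t'^{-1}Wt'\subset V$ by \eqref{eq_cycle}. So $V$ is stable under $S_0$. It contains $U\cap R$, so it is stable under $S$.
\end{proof}

It remains to choose $V$ so large that all relations of $\Gamma_+$ hold modulo $V$. This needs an argument, because $\Gamma_+$ need not be finitely presented as a monoid.

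\begin{lem}\label{lem_J}
Every compact subset of $G_2$ lies in a compactly generated open subgroup $J\subset G_2$ such that $J\cap R$ is compact and $J$ is stable under all $c_i$.
\end{lem}

\begin{proof}
The nilpotent group $\Lambda_2$ has a finite presentation. Let $\lambda_1,\dots,\lambda_m$ be lifts of its generators, and let $J_0$ be the subgroup that they generate. The given compact set and the elements $c_i^{-1}\lambda_jc_i$ lie in $J_0A$ for some compact $A\subset R$. Choose a compact open subgroup $W\subset R$ that is stable under all $c_i$ and $\lambda_j^{\pm1}$, and that contains $A$ and the values of the defining relators at $\lambda_1,\dots,\lambda_m$. Then $J_0$ normalizes $W$, and $J_0\cap R\subset W$. The subgroup $J=J_0W$ satisfies $J\cap R=W$ and has the required properties.
\end{proof}

\begin{lem}\label{lem_bounded}
The elements $p^{-1}q$, where $p$ and $q$ are words in $S_0$ with $pR=qR$, lie in a compact subset of $R$.
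\end{lem}

\begin{proof}
For $a\in\N^r$, where $\N$ includes $0$, put $c^a=c_1^{a_1}\cdots c_r^{a_r}$. The group $G_0/G_2$ is abelian. So the monoid
$$
E=\{(e,e')\in\N^r\times\N^r\mid c^eG_2=c^{e'}G_2\}
$$
is the intersection of $\N^{2r}$ with a subgroup of $\Z^{2r}$. By Gordan's lemma it is finitely generated. Choose a subgroup $J$ as in Lemma~\ref{lem_J} that contains all $(c_jc_i)^{-1}c_ic_j$, and contains $(c^e)^{-1}c^{e'}$ for the generators $(e,e')$ of $E$.

Since $Jc_i\subset c_iJ$, the cosets $xJ$, where $x$ is a product of elements $c_i$, form a monoid under the rule $xJ\cdot x'J=xx'J$. This monoid is commutative, and $c^eJ=c^{e'}J$ for all $(e,e')\in E$.

Let $pR=qR$. By \eqref{eq_normal_form}, $p\in c^aJt$ and $q\in c^{a'}Jt'$ for some $a,a'\in\N^r$ and $t,t'\in\Theta$. The pair $(a,a')$ belongs to the set
$$
E_{t,t'}=\{(b,b')\in\N^r\times\N^r\mid c^btG_2=c^{b'}t'G_2\}.
$$
By Dickson's lemma, this set has finitely many minimal elements in the coordinatewise order. Write $(a,a')=(b,b')+(e,e')$ with $(b,b')$ minimal and $(e,e')\in\N^{2r}$. Then $(e,e')\in E$. Hence $c^aJ=c^ec^bJ$ and $c^{a'}J=c^ec^{b'}J$. It follows that
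$$
p^{-1}q\in(t^{-1}Jt)\cdot y\cdot(t'^{-1}Jt'),\qquad y=t^{-1}(c^b)^{-1}c^{b'}t'\in G_2.
$$
Only finitely many elements $y$ and subgroups $t^{-1}Jt$ occur here. These subgroups lie in $G_2$ and are compactly generated. By Lemma~\ref{lem_J}, all of them and all the elements $y$ lie in one subgroup $J'$ with $J'\cap R$ compact. Thus $p^{-1}q\in J'\cap R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_group}]
Assertion (a) is Proposition~\ref{propos_R}. By Lemma~\ref{lem_S_tame}, there is a compact open subgroup $V\subset R$ that satisfies (b) and contains both $U\cap R$ and the compact set of Lemma~\ref{lem_bounded}. By (b), every element of $P$ lies in $pV$ for some word $p$ in $S_0$. This gives (c).

To prove (d), we return to the original set $S$, which need not contain $U$. Let $\overline S$ be its image in $\Gamma$. The subgroups $U$ and $V$ are commensurable, so by (c),
$$
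\nu(k)\asymp|S^kV/V|=|\overline S^k|.
$$
Let $\Gamma'\subset\Gamma\times\Z$ be the infinite virtually nilpotent group generated by $\overline S\times\{1\}$. By the theorem of Bass and Guivarc'h \cite{Bas72,Gui73}, its balls of radius $k$ have size $\asymp k^{d+1}$ for an integer $d\ge0$. The set of products of at most $k$ elements of $\overline S\times\{1\}$ has size $b(k)=\sum_{j\le k}|\overline S^j|$. Hence $b(k)=O(k^{d+1})$.

On the other hand, the isoperimetric inequality for groups \cite{CS93} provides $c>0$ such that every finite set $F\subset\Gamma'$ satisfies $|sF\setminus F|\ge c|F|^{d/(d+1)}$ for some generator $s$. So $b(k+1)-b(k)\ge c\,b(k)^{d/(d+1)}$, and therefore $b(k)\asymp k^{d+1}$. Since $|\overline S^k|$ is non-decreasing, $|\overline S^k|\asymp k^d$.
\end{proof}

\section{End of the proof for correspondences}\label{section_end}

Let $K=\Bbbk(X)$, and let $\Omega$ be an algebraic closure of $K$. With the topology of pointwise convergence, $\Aut(\Omega/\Bbbk)$ is a totally disconnected locally compact group. Its compact open subgroups are the groups $\Gal(\Omega/L)$, where $L\subset\Omega$ is finitely generated over $\Bbbk$ and $\Omega$ is algebraic over $L$; see \cite[Section~6.3]{Shi71}. Put $U=\Gal(\Omega/K)$.

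The inclusion $K\subset\Omega$ is a generic point $\xi\in X(\Omega)$. Every $\Bbbk$-embedding of $K$ in $\Omega$ extends to an automorphism of $\Omega$. So the generic points in $X(\Omega)$ are the points $g\xi$, and they correspond bijectively to the cosets $gU$. For a correspondence $T$, put
$$
S=\{g\in\Aut(\Omega/\Bbbk)\mid(\xi,g\xi)\in T\}.
$$
This is a finite union of double cosets of $U$, one for each irreducible component of $T$. The images of $g\xi$ are the points $gs\xi$ with $s\in S$. Therefore
$$
\nu_T(k)=|S^k/U|.
$$
The components of $T^k$ correspond to the double cosets $UpU\subset S^k$. The degree of such a component over the first factor is $|UpU/U|$.

\begin{proof}[Proof of Theorem~\ref{theorem_main}]
Clearly (2) implies (1). If (3) holds, then $\nu_T(k)\le\deg\varphi\cdot|\CS^k|$. This gives (1), since finitely generated virtually nilpotent groups have polynomial growth.

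Suppose that (1) holds. Apply Theorem~\ref{theorem_group} to the open subgroup $G$ generated by $S$. Its assertion (d) gives (2).

Let $L$ be the fixed field of $V$. For $a\in L$, $v\in V$ and $p\in P$, assertion (b) gives $v(pa)=p(p^{-1}vp)a=pa$. Hence $pL\subset L$. So every $p\in P$ defines a dominant rational self-map $f_p$ of any model $Y$ of $L$. We have $f_{pq}=f_q\circ f_p$, and $f_p=f_q$ if and only if $pV=qV$. By (c), the rule $f_p\mapsto p^{-1}R$ embeds the monoid $\Sigma=\{f_p\mid p\in P\}$ in the virtually nilpotent group $G/R$.

The maps $f_u$ with $u\in U$ form a finite group $H$, whose fixed field is $L\cap K$. Take for $Y$ the normalization in $L$ of a projective model of $L\cap K$. Then $H$ acts on $Y$ by automorphisms. The inclusion $L\cap K\subset K$ defines a dominant generically finite map $\varphi\colon X\dashrightarrow Y/H$.

The set $\CS=\{f_s\mid s\in S\}$ is finite and satisfies $H\CS H=\CS$. If $T$ is irreducible, then $\CS$ is a single double coset of $H$. Let $y\in Y(\Omega)$ be the generic point given by the inclusion $L\subset\Omega$. Then $\pi(y)=\varphi(\xi)$, and $\varphi(s\xi)=\pi(f_s(y))$ for $s\in S$. Thus $\varphi(T(\xi))=T_0(\varphi(\xi))$, which proves (3).

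Finally, $VpU\subset pVU$ for $p\in P$. Hence
\begin{equation}\label{eq_degree}
|UpU/U|\le[U:U\cap V]\cdot[V:U\cap V],
\end{equation}
and the degrees of the components are uniformly bounded.
\end{proof}

\begin{remark}\label{rem_p}
In positive characteristic the fixed fields of compact open subgroups are the perfect closures of finitely generated fields. The same proof gives Theorem~\ref{theorem_main}, provided that rational maps are understood as maps of the perfections of varieties and degrees as separable degrees.
\end{remark}

\begin{remark}
Suppose that an $n$-valued group acts on $X$ by correspondences, and that products of at most $k$ of its finitely many generators contain only polynomially many distinct elements. Then Theorem~\ref{theorem_main} applies to the union of the correspondences given by the generators. By the classification in \cite{BGV22}, this covers every such action of a finitely generated involutive commutative two-valued group.
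\end{remark}

The theorem also has content for single-valued maps, since semigroups of dominant maps are cancellative on one side only.

\begin{cor}\label{cor_maps}
A finitely generated semigroup of dominant rational self-maps of $X$ has polynomial growth if and only if it descends, along a dominant generically finite map $X\dashrightarrow X_0$, to a semigroup of rational self-maps of $X_0$ that embeds in a virtually nilpotent group.
\end{cor}

\begin{proof}
The descent is boundedly many-to-one, which proves sufficiency. For necessity, let $T$ be the union of the graphs of the generators. Then $U$ is stable under $P$. So the image $\overline U$ of $U$ in $G/R$ is a finite normal subgroup, and the compact open subgroup $UV$ is stable under $P$. Take for $X_0$ a model of its fixed field $L\cap K$. Two elements $p,q\in P$ induce the same map of $X_0$ if and only if $pV=quV$ for some $u\in U$. By assertion (c) of Theorem~\ref{theorem_group}, this means that they have the same image in $(G/R)/\overline U$.
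\end{proof}

One-sided cancellation alone would not suffice here. The monoid $\langle a,b\mid ab=b^2\rangle$ is left cancellative and consists of the elements $b^ia^j$. So it has quadratic growth, whereas its image in any group has at most linear growth.

\begin{cor}
Consider a connected vertex-transitive directed graph with finite non-zero in-degree and out-degree. Let $\nu(k)$ be the number of endpoints of directed walks of length $k$ from a vertex $o$. If $\nu(k)\le k^D$ for infinitely many $k$, then $\nu(k)\asymp k^d$ for an integer $d$. Moreover, the stabilizer of $o$ has uniformly bounded orbits on the set of descendants of $o$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{theorem_group} to the automorphism group, the stabilizer $U$ of $o$, and the set $S$ of automorphisms that take $o$ to an out-neighbour. The last assertion is \eqref{eq_degree}.
\end{proof}

\section{Concluding remarks}\label{section_conclusion}

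Theorem~\ref{theorem_main} reduces the study of multivalued maps of polynomial growth to that of virtually nilpotent semigroups of single-valued rational maps. It does not list these semigroups. Such a list would include the classification of commuting rational maps, which in dimension one goes back to Julia, Fatou and Ritt.

Our hypothesis is a polynomial bound, and we prove nothing about growth between polynomial and exponential.

\begin{question}
Is there, in some dimension, a correspondence whose growth function is superpolynomial and subexponential?
\end{question}

The theorem of Tessera and Tointon requires a polynomial bound at only one sufficiently large scale. The means $M_j$ of Section~\ref{section_quotient} use infinitely many scales. A one-scale version of Theorem~\ref{theorem_group} would turn Veselov's criterion into a finite test.

\begin{question}
Given $D$ and the degrees of $T$ over the two factors, is there $k_0$ such that the inequality $\nu_T(k)\le k^D$ for a single $k\ge k_0$ implies the conclusions of Theorem~\ref{theorem_main}?
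\end{question}

\end{document}
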